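# The connectivity of finite $H$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first nonzero homotopy group of a noncontractible finite $H$-space lies in degree 1, 3, or 7. Jeanneret and Lin had proved this for $H$-spaces whose mod 2 homology ring is associative.

## 1. Introduction

In [1], Adams proved that $S^1$, $S^3$, and $S^7$ are the only connected spheres which admit a multiplication with unit. A *finite $H$-space* is a connected space with such a multiplication and with the homotopy type of a finite complex. It is an old question whether its first nonzero homotopy group must lie in one of the same three degrees. In [5], Browder showed that this degree is odd, and in [7], Clark showed that it is 1 or 3 for a loop space. Thomas [22] restricted it when the mod 2 cohomology is primitively generated. Assuming that the ring $H_*(X;\mathbb F_2)$ is associative, Lin [18] showed that the degree is 1, 3, 7, or 15, and Jeanneret and Lin [10, 19] eliminated 15.

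In this paper, we answer the question with no associativity hypothesis.

**Theorem 1.1.** *The first nonzero homotopy group of a noncontractible finite $H$-space lies in degree $1$, $3$, or $7$. In particular, every $7$-connected finite $H$-space is contractible.*

Our work is at the prime 2. Unless otherwise indicated, homology and cohomology have coefficients in $\mathbb F_2$.

**Theorem 1.2.** *Let $X$ be a simply-connected finite $H$-space such that $\widetilde H^*X\ne0$ and $H^*X$ has no indecomposables of even degree. Then the first nonzero group $\widetilde H^kX$ has $k=3$ or $7$.*

To deduce Theorem 1.1, we quote the loop space theorem. It says that if $X$ is a simply-connected finite $H$-space, then $H_*(\Omega X;\mathbb Z)$ is torsion-free and $H^*X$ has no indecomposables of even degree. It is due to Lin [15] at odd primes. At 2, Lin [16] proved it for associative homology, and we use Kane's version [13]. By the Hurewicz theorem, the first nonzero homotopy group of such an $X$ is therefore free abelian. Its degree is thus the $k$ of Theorem 1.2, and Theorem 1.1 follows. The loop space theorem is not used again.

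The proof of Theorem 1.2 has two parts. The first, Theorem 2.1, restricts the generators of $H^*X$ whose degrees are not $7$ mod $8$. It is proved in Section 4, by a downward induction of the kind introduced by Thomas. The use of the homotopy commutativity of $\Omega X$ comes from Zabrodsky [23] and Lin [18], and the use of Milnor primitives in such inductions from Kane [13] and Lin [16]. We do not choose generators with controlled coproducts, which is the usual role of associativity. Instead we filter the projective plane of $X$ by the bar construction and show that the error terms vanish.

The second part, in Sections 2 and 3, studies Adams operations on the projective plane, as in Adams and Atiyah [3] and Jeanneret and Suter [11]. To eliminate degree 15 we also need a congruence coming from $q$-expansions of modular forms, in the spirit of Laures [14].

## 2. The projective plane

In this section, we state a result which will be proved in Section 4, and use it to describe the projective plane in low degrees.

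Let $X$ be as in Theorem 1.2. Let $G^n$ be the group of indecomposables of $H^*X$ in degree $n-1$, and let $N$ be least with $G^N\neq0$. Thus $N$ is even and $N\ge4$. We must show that $N\le8$.

**Theorem 2.1.** *Let $e=2$ or $4$. Suppose $n\equiv e \bmod 2e$ and $4<n\le4N-6$, and let $2^i<n<2^{i+1}$.*

*(a) $G^n=Sq^{(n-e)/2}G^{(n+e)/2}$.*

*(b) If $G^n\ne0$, then $G^{n-2^i+e}\ne0$.*

*(c) If $n$ is the least such integer with $G^n\ne0$, then $n=2^{i+1}-e$.*

When homology is associative, part (a) is contained in [17, 18].

By (a), either $N=4$ or $8\mid N$. Through the end of Section 3, we assume that $N\ge16$ and seek a contradiction.

Call an integer $n\le4N-6$ *exceptional* if $G^n\ne0$ and $8\nmid n$. By (a), it equals $2n'-2$ or $2n'-4$ with $G^{n'}\ne0$, so $n\ge2N-4$. For $4\mid M$ we have $Sq^{M-2}=Sq^2Sq^{M-4}+Sq^{M-3}Sq^1$. Hence (a) and (c) show that the least exceptional integer, if there is one, is $2M-4$ with $M$ a power of 2, and
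$$G^{2M-4}=Sq^{M-4}G^M.\tag{2.2}$$

Let $E$ be the projective plane of $X$, the cofiber of the Hopf construction $X*X\to\Sigma X$. By [6], there is an exact sequence
$$\widetilde H^{n-2}X\xrightarrow{\bar\Delta}\widetilde H^{n-2}(X\wedge X)\xrightarrow{j}\widetilde H^nE\xrightarrow{\iota}\widetilde H^{n-1}X\xrightarrow{\bar\Delta}\widetilde H^{n-1}(X\wedge X),$$
where $\bar\Delta$ is the reduced coproduct, and $yy'=j(\iota y\otimes\iota y')$. Let $\pi:\widetilde H^nE\to G^n$ be induced by $\iota$.

**Proposition 2.3.**

*(a) If $\pi y\ne0$, then $y^2\ne0$. The map $\pi$ is bijective for even $n<2N$.*

*(b) If $n\le4N-6$ is even and $\widetilde H^nE\ne0$, then either $G^n\ne0$, or $n=n'+n''$ with $G^{n'}$ and $G^{n''}$ nonzero.*

*(c) If $n\le3N+4$ is odd and $H^nE\ne0$, then $n=3N-1$, or $n=2n'-1$ with $G^{n'}\ne0$. All classes in these degrees are reductions of $\mathbb Z_{(2)}$-classes.*

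*(d) $H^nE=0$ if $n\le3N+4$ and $n\equiv1,2,3,5\bmod 8$.*

*Proof.* Even-degree classes of $X$ are decomposable, and $\bar\Delta(ab)\equiv a\otimes b+b\otimes a$ modulo decomposables in either factor. So $x\otimes x\notin\operatorname{im}\bar\Delta$ if $x$ is indecomposable. Generators of degree less than $3N-3$ are primitive, since $H^*(X\wedge X)$ is even in that range. This gives (a).

Decomposable primitives are squares [21], and monomials of length four in the generators have degree at least $4N-4$. This gives (b).

In the range of (c), $H^nE$ is spanned by two kinds of classes. The first are the images under $j$ of cubic monomials in the bottom generators, which are integral classes. The second are lifts of squares of primitive generators. If $\iota y=x$ with $|y|=n'$, then $Sq^1Sq^{n'-2}y$ is such a lift of $x^2$, and it is integral.

For (d), note that if $2n'-2\le3N+4$ and $G^{n'}\neq 0$, then $n'<2N-4$, and so $8\mid n'$. Also, a sum of two exceptional integers exceeds $3N+4$. Now apply (b) and (c). ∎

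## 3. Adams operations

In this section, we prove Theorem 1.2. Everything is localized at 2, and $\nu(-)$ is the 2-adic valuation.

Let $Z$ be the $(3N+4)$-skeleton of a minimal cell structure on $E$. By 2.3(c), its even integral cohomology is torsion-free. Thus $K(Z)$ and its skeletal filtration are detected by the Chern character. We write $\xi_k\in H^{2k}(Z;\mathbb Q)$ for the component of $\operatorname{ch}\xi$ of *weight* $k$. The operation $\psi^p$ multiplies it by $p^k$.

Let $\chi$ be the conjugation in the Steenrod algebra. Adams' integrality theorem [2] says that if $\xi_k=0$ for $k<a$, then
$$2^r\xi_{a+r}\ \text{ is integral, and is congruent mod 2 to }\ \chi(Sq^{2r})\xi_a.\tag{3.1}$$
We then call $\xi$ a *lift* of $\xi_a$, or of its mod 2 reduction. By 2.3(d), every class whose degree is divisible by 8 survives in the Atiyah–Hirzebruch spectral sequence for $KO$. It therefore has a lift whose components of odd weight vanish. We always choose such lifts in $K(Z)$.

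**Lemma 3.2.** *Suppose $d\le3N$ and no integer $\le d$ is exceptional. If $8\mid m$ and $m+16i+8\le d$, then*
$$Sq^{16i}Sq^8=Sq^8Sq^{16i}=Sq^{16i+8}\quad\text{on }H^mE.$$

*Proof.* In this range, the even cohomology lies in degrees divisible by 8 and is killed by $Sq^1$, $Sq^2$, and $Sq^4$. So the $Sq^{8i}$ act on it subject to the Adem relations for the $Sq^i$. Since
$$Sq^{2i}Sq^1+Sq^1Sq^{2i}=(Sq^2Sq^1+Sq^1Sq^2)Sq^{2i-2},$$
it suffices to treat $i=1$.

Let $m=2a$, let $\xi$ lift $y\in H^mE$, and put
$$\xi'=(3^{-a-4}\psi^3-1)(3^{-a}\psi^3-1)\xi.$$
This vanishes below weight $a+8$. In weights $a+8$ and $a+12$, it is an odd multiple of $2^9\xi_{a+8}$ and $2^9\xi_{a+12}$, respectively. Hence $\frac12\xi'_{a+8}$ is integral and reduces to $\chi(Sq^{16})y$. Let $\eta$ lift it. Then $(\xi'-2\eta)_{a+12}$ is integral, so $2^{12}\xi_{a+12}\equiv2^4\eta_{a+12}$ mod 2. By (3.1),
$$\chi(Sq^{24})y=\chi(Sq^8)\chi(Sq^{16})y,$$
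which says that $Sq^{16}Sq^8y=Sq^8Sq^{16}y$. ∎

**Lemma 3.3.** *If $N\ge24$, then no integer $\le3N$ is exceptional.*

*Proof.* Otherwise let $2M-4$ be the least one, so that $M\ge32$ and $2M\le3N$. By (2.2) and 2.3(a), there is $y\in H^ME$ such that $w=Sq^{M-4}y$ has $w^2\ne0$. Put $z=Sq^8y$. By Lemma 3.2 and the Adem relations,
$$w=Sq^4Sq^{M-8}y=Sq^4Sq^{M-16}z=Sq^{M-12}z.$$

We have $2M+12\le4N-6$ and $G^{16}=0$, so $G^{2M+12}=0$ by 2.1(b). Since $2M+12<(2M-4)+N$, it follows from 2.3(b) that $H^{2M+12}E=0$. Thus $Sq^{M+4}z=0$.

Expand $Sq^{2M-24}Sq^{M+4}z$ by the Adem relation, as a sum of terms $Sq^{3M-20-c}Sq^cz$. Those with $c<M-14$ vanish by instability, and those with $c=M-14$ or $M-13$ vanish by 2.3(d). The remaining term gives $Sq^{2M-8}w=0$. Applying $Sq^4$ and using $H^{2M-3}E=0$, we obtain the contradiction
$$w^2=Sq^{2M-6}Sq^2w=Sq^{2M-6}Sq^{M-2}y=Sq^{2M-5}Sq^{M-3}y=0.\qquad∎$$

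**Proposition 3.4.** *The case $N\ge24$ does not occur.*

*Proof.* Lemma 3.2 now applies with $d=3N$. Let $y\in H^nE$, where $n\equiv8$ mod 16 and $2n+16\le3N$. Then
$$(Sq^8y)^2=Sq^{16}Sq^8Sq^{n-8}y=Sq^{24}Sq^{n-8}y.$$
This is a multiple of $Sq^{n+16}y=0$. By 2.3(a), $Sq^8y=0$. Hence $y^2=Sq^{n-8}Sq^8y=0$, and so $y=0$.

It follows that $16\mid N$. Moreover, if $g=\lfloor N/32\rfloor\ge1$, the even cohomology of $E$ below degree $N+16g$ lies in degrees divisible by 16.

Now take $0\ne y\in H^NE$, with lift $\xi$, and write $N=2a$. We claim that $\chi(Sq^{8l})y=0$ for $0<l\le N/8$. This is clear for $l=1$. For $l\ge2$, put $b=\min(g,\lfloor l/2\rfloor)$. The class $\prod_{0\le i<b}(\psi^3-3^{a+8i})\xi$ vanishes below weight $a+8b$. By (3.1), $2^{4l-8b+v}\xi_{a+4l}$ is integral, where
$$v=\sum_{0\le i<b}\nu(3^{4l-8i}-1)=\sum_{0\le i<b}\bigl(4+\nu(l-2i)\bigr).$$
If $l$ is odd, $v=4b$. If $l$ is even, then $l/2\le2b+1$, and $v\le5b+\nu((l/2)!)\le7b$. In both cases $2^{4l}\xi_{a+4l}$ is even, which proves the claim.

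Therefore $y^2=\sum_{l>0}Sq^{N-8l}\chi(Sq^{8l})y=0$, contrary to 2.3(a). ∎

For the rest of this section, $N=16$. By 2.1 and 2.3, the positive-dimensional cells of $Z$ lie in dimensions
$$16,\ 24,\ 28,\ 30,\ 31,\ 32,\ 40,\ 44,\ 46,\ 47,\ 48,\ 52.$$
The 48-cells are attached to the 47-cells with degree zero, and $\pi_4^s=0$. So there is a stable map from $Z/Z^{(31)}$ to a wedge of 47-spheres which is the identity on the 47-cells. Its fiber $W$ has the same cells as $Z$ in dimensions $32,40,44,46,48,52$, and no others.

Let $\Lambda$ be the group of Chern characters $\lambda$ of elements of $K(W)$ with $\lambda_{23}=0$. An element of $K(Z)$ which is concentrated in even weights $\ge16$ gives an element of $\Lambda$. We let a sequence of five scalars act on such characters by multiplying the components of weights $16,20,22,24,26$. For example, $\Lambda$ is preserved by
$$S=3^{-16}\psi^3-1=(0,\ 80,\ 728,\ 6560,\ 59048).$$

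**Lemma 3.5.** *$\Lambda$ is preserved by every sequence divisible by $2^{10}$, and by*
$$\varepsilon=(0,\ 240,\ -504,\ 480,\ -264).$$

*Proof.* By (3.1) and downward induction on $k$, the group $2^{26-k}H^{2k}(W;\mathbb Z_{(2)})$ consists of Chern characters. Using (3.1) again gives the first assertion. It also shows that a sequence divisible by $2^6$ sends $\lambda\in\Lambda$ into $\Lambda$ if $\lambda_{16}=0$. Now $\varepsilon-3S$ is divisible by $2^6$. So it suffices to find, for each integral $x\in H^{32}$, one $\lambda\in\Lambda$ with $\lambda_{16}=x$ and $\varepsilon\lambda\in\Lambda$.

We use the following facts about $tmf$ [4, 9]. Its 2-local homotopy vanishes in degrees 7, 11, 13, and 19, and $\pi_{15}$ is generated by $\eta\kappa$, where $\kappa\in\pi_{14}$ has finite order. Its rational homotopy is the ring $\mathbb Q[c_4,c_6]$ of modular forms. There is a map $tmf\to K[[q]]$ inducing $q$-expansion.

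Let $L=tmf\cup_\kappa e^{15}$. Then $\eta\kappa$ vanishes in $L$, and $\pi_{19}L=0$. The map to $K[[q]]$ extends over $L$. The class $x$ defines a map from the bottom cells of $W$ to $\Sigma^{32}tmf$, which extends over the 46-skeleton. Its composite with $\Sigma^{32}tmf\to\Sigma^{32}L$ extends over $W$. The resulting element of $K[[q]]^0(W)$ has character
$$x+x_{20}c_4+x_{22}c_6+x_{24}c_4^2+x_{26}c_4c_6$$
for some rational classes $x_k$, where $c_4=1+240q+\cdots$ and $c_6=1-504q+\cdots$. If $\lambda$ is its constant term, then its coefficient of $q$ is $\varepsilon\lambda$. ∎

**Proposition 3.6.** *If $N=16$, then $G^{28}=0$.*

*Proof.* Let $y\in H^{16}E$ have lift $\xi$. Put $z=Sq^8y$ and $w=Sq^4z=Sq^{12}y$. By 2.1(a) and 2.3(a), it suffices to show that $w^2=0$.

The operator $T=3^{-8}\psi^3-1$ acts in weights $8,12,14$ by $0,80,728$. At these three values, the polynomial
$$h(t)=128+24t-\tfrac7{351}\,t(t-80)$$
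equals $2^7,2^{11},2^{13}$. Hence the classes
$$\zeta=\psi^2\xi-2h(T)\xi,\qquad \beta=-\tfrac1{351}\,T(T-80)(T-728)\xi$$
lie in $\Lambda$. Since $\psi^2\xi\equiv\xi^2$ mod 2, we have $\zeta=\xi^2+2\alpha$, with $\alpha\in K(Z)$ also lying in $\Lambda$.

Comparing components gives $2\beta=\mu\zeta$, where
$$\mu_k=\frac{t(t-80)(t-728)}{44928+8984t-7t^2-351\cdot2^{k-1}},\qquad t=3^{k-8}-1.$$
Substituting the five values of $k$, we find that, mod $2^{11}$,
$$\begin{aligned}\mu&\equiv(1184,\ 1520,\ 1336,\ 1344,\ 1160)\\&\equiv1184+324S-3S^2-\varepsilon+(0,0,0,0,5\cdot2^8).\end{aligned}\tag{3.7}$$

We claim that $S^2\xi^2$ and $\varepsilon\xi^2$ lie in $2\Lambda$. In $K(Z)/2$ we have $S^2\xi^2=(T(T-80)\xi)^2$, which is zero because it has filtration at least 56. Next, the class $3T\xi-\frac2{351}T(T-80)\xi$ begins
$$240\xi_{12}-504\xi_{14}+c\,\xi_{16},\qquad c\equiv480 \bmod 2^8.$$
As $2^8\xi_{16}$ is integral, we may add a lift of $(480-c)\xi_{16}$ to obtain a class $\xi'$ beginning $240\xi_{12}-504\xi_{14}+480\xi_{16}$. Multiplying out shows that $\varepsilon\xi^2=2\xi\xi'$. This proves the claim.

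Since $\mu\zeta\in2\Lambda$, it now follows from (3.7) and Lemma 3.5 that $2^8\zeta_{26}\in2\Lambda$. Thus
$$2^8\zeta_{26}=(2^4\xi_{12})(2^5\xi_{14})+2^9\alpha_{26}$$
is twice an integral class. Apply (3.1) to $\xi$, $T\xi$, $\alpha$, and $S\alpha$. The three classes on the right are integral, and they reduce to $z$, $w$, and $\chi(Sq^{12})\chi(Sq^8)x$, where $x\in H^{32}E$ is the reduction of $\alpha_{16}$. Hence
$$zw=\chi(Sq^{12})\chi(Sq^8)x.$$

The cohomology of $E$ vanishes in degrees 33 through 39. So $Sq^{20}$ is the only admissible monomial of degree 20 which can act nontrivially on $x$, and $Sq^4Sq^{20}x=\binom{19}4Sq^{24}x=0$. Therefore $Sq^4(zw)=0$. But $Sq^1z=Sq^2z=0$ and $Sq^4w=Sq^4Sq^4z=0$, so $Sq^4(zw)=w^2$. ∎

*Completion of proof of Theorem 1.2.* By Propositions 3.4 and 3.6 and (2.2), we have $N=16$ and there are no exceptional integers. So Lemma 3.2 applies with $d=48$.

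Take $y\ne0$, and keep the notation above. Then $z^2=Sq^8Sq^{16}Sq^8y=Sq^8Sq^8y^2=0$, so $z=0$. Thus $\frac12(T\xi)_{12}$ is integral. Let $z'$ be its reduction and $\eta$ a lift. Since $(T\xi-2\eta)_{16}$ is integral, $2^8\xi_{16}\equiv2^4\eta_{16}$ mod 2. By (3.1), $y^2=Sq^8z'$. Then
$$(z')^2=Sq^{16}Sq^8z'=Sq^{16}y^2=z^2=0.$$
By 2.3(a), $z'=0$. Hence $y^2=0$, a contradiction. ∎

## 4. Steenrod operations in $H^*(\Omega X)$

In this section, we prove Theorem 2.1. We no longer assume that $N\ge16$.

Let $A=H^*(\Omega X)$ and $A_*=H_*(\Omega X)$. These dual Hopf algebras are associative and commutative, whatever the multiplication on $X$. Let $P$ be the primitives of $A$.

By Borel's theorem, $H^*X$ is a tensor product of algebras $\mathbb F_2[x]/(x^{2^h})$ with $|x|$ odd. The Eilenberg–Moore spectral sequence for $A$ is therefore even, and collapses (compare [12]). Its primitives are spanned by the suspensions of the $x$ and, when $h\ge2$, transpotences of degree $2^h|x|-2$. So $A$ is even and $P$ is finite-dimensional. Moreover, suspension identifies $G^n$ with the primitives of degree $n-2$ when $n\le4N-6$.

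We grade even modules by *weight*, which is half the degree and is now denoted $|\cdot|$. On them, the operations $R^i=Sq^{2i}$ satisfy the Adem relations for the $Sq^i$. In this copy of the Steenrod algebra, let $q_t$ and $r_t$, for $t\ge0$, be the Milnor basis elements dual to $\xi_{t+1}$ and $\xi_{t+1}^2$ [20]. Their weights are $2^{t+1}-1$ and $2^{t+2}-2$. The $q_t$ are commuting derivations of square zero, and
$$\Delta r_t=r_t\otimes1+q_t\otimes q_t+1\otimes r_t,\qquad r_0^2=q_1q_0,\qquad r_t^2=0\quad(t\ge1).$$
Operations act on the right in homology.

For $y$ of weight $n$ in an unstable module, put $L_iy=R^{n-i}y$. For $t\ge1$,
$$q_0L_1y=nL_0y,\qquad q_tL_1y=L_0q_{t-1}y,\qquad L_2L_1y=0,\tag{4.1}$$
and, if $n$ is even,
$$r_0L_2y=\tbinom n2L_0y+L_2q_0y,\qquad r_tL_2y=L_0r_{t-1}y+L_2q_ty.\tag{4.2}$$
These are checked on the universal example $y=x_1\cdots x_n$, with $|x_j|=1$. There $L_iy$ is $y^2$ times the $i$th elementary symmetric function of the $x_j^{-1}$. Also $q_t$ and $r_t$ are the coefficients of $s$ and $s^2$ in the substitution $x_j\mapsto x_j+sx_j^{2^{t+1}}$.

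We now filter the projective plane. Let $B_k$ be the $k$th stage of the bar construction on a group model of $\Omega X$, so that $B_1=\Sigma\Omega X$ and $B_\infty\simeq X$. Looping the multiplication of $X$ gives a loop map. Hence, as in [8], the multiplication can be deformed so as to send $B_i\times B_j$ into $B_{i+j}$ and to induce the shuffle product $\operatorname{sh}$ on the bar complex of $A_*$. This requires no associativity in $X$. Put
$$F_s=\Sigma B_{s-1}\cup\operatorname{Cone}\Bigl(\bigcup_{i+j\le s-2}B_i*B_j\Bigr).$$

The group $\mathcal K_s=H_*(F_s,F_{s-1})$ is spanned by symbols
$$[a_1|\cdots|a_{s-1}]\qquad\text{and}\qquad[a_1|\cdots|a_i]*[b_1|\cdots|b_j],\quad i+j=s-2,\quad i,j\ge1,$$
whose entries lie in the augmentation ideal of $A_*$. If their weights sum to $m$, we say that the symbol has *internal weight* $m$; its degree is then $2m+s$. The complex $(\mathcal K,\partial)$ is the mapping cone of the shuffle product, so
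$$\partial(a*b)=\partial a*b+a*\partial b+\operatorname{sh}(a,b).$$
Steenrod operations act on the entries by the Cartan formula. Let $\mathcal K^s$ be the dual of $\mathcal K_s$. In internal weight $m$, the operation $R^m$ on $\mathcal K^s$ squares every entry. It is therefore dual to applying the Verschiebung $V$ of $A_*$ to every entry.

Let $I$ be the quotient of $\widetilde H^*F_4$ by the Steenrod submodule generated by the classes of odd degree. We abbreviate $[a]*[b]$ to $a*b$.

**Lemma 4.3.**

*(a) Restriction to $F_2$ maps $I$ onto $P$, with kernel the image $D$ of $\mathcal K^4$. A lift $\tilde p$ of $p\in P$ has weight $|p|+1$, and $L_1\tilde p$ lifts $p^2$.*

*(b) Elements of $D$ have well-defined values on the symbols $a*a$ and $a*b+b*a$. We have $L_0\tilde p\in D$ and $\langle L_0\tilde p,a*a\rangle=\langle p,a\rangle$.*

*(c) The connecting map induces $\lambda:I\to\mathcal K^5$, commuting with Steenrod operations. Its values vanish on $\partial\mathcal K_6$, and $\langle\lambda d,\alpha\rangle=\langle d,\partial\alpha\rangle$ for $d\in\mathcal K^4$.*

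*Proof.* The even cohomology of $F_3$ is $P$, and $\mathcal K^s$ lies in degrees of the parity of $s$. Parts (a) and (c) follow from the exact sequences of the filtration.

For (b), restrict to $C=F_3\cup\operatorname{Cone}(B_1*B_1)$. The 2-local homology of $C/F_2$ is made up of the kernel and cokernel of $a*b\mapsto[a|b]-[b|a]$, so it is torsion-free. Since $H^{\rm odd}(C/F_2)$ maps onto $H^{\rm odd}C$, the latter is a Steenrod submodule. Thus $I$ maps to $H^*C/H^{\rm odd}C$. The kernel of restriction from this quotient to $F_2$ is dual to the symmetric tensors, which gives the pairing. Finally, $C$ is the cofiber of the Hopf construction on $B_1\times B_1\to B_2$, and the last assertion is the usual formula for a cup square in such a cofiber. ∎

The next result treats the primitives of even weight.

**Proposition 4.4.** *If $m$ is even and $2^{t+1}\le m<2^{t+2}$, then $P^m\subset q_tP$.*

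*Proof.* Let $J_t$ be the ideal of $A$ generated by $q_tA$. It is stable under every $q_j$, and it vanishes below weight $2^{t+1}$. We first show that every primitive $u\in J_t$ of even weight has the form
$$u=q_tp+b^2,\qquad p\in P,\quad b\in J_t\cap P.\tag{4.5}$$

Let $c$ be the antipode of $A$, and put $\delta(a)=\sum c(a')\,q_t(a'')$, where $\Delta a=\sum a'\otimes a''$. Since $q_t$ is both a derivation and a coderivation, $\delta$ kills decomposables and takes primitive values. It agrees with $q_t$ on $P$. Also $q_ta=\sum a'\delta(a'')$, so $J_t$ is generated by the primitives $\delta(A)$. By [21], $J_t\cap P$ is then spanned by their $2^i$th powers, and each indecomposable of odd weight is represented by a primitive. This proves (4.5).

Next we show that if $p\in P$, $p^2\in J_t$, and $\tau\in A_*$ annihilates $J_t$, then $q_tL_1\tilde p\in D$ and
$$\langle q_tL_1\tilde p,\tau*\tau\rangle=0.\tag{4.6}$$
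By (4.5), $L_1\tilde p=q_t\tilde p'+L_1\tilde b+d$, with $b\in J_t\cap P$ and $d\in D$. Apply $q_t$. The first term dies. By (4.1), the second becomes a multiple of $L_0\tilde b$ or $L_0q_{t-1}\tilde b$, which vanishes on $\tau*\tau$ by 4.3(b). The third vanishes on $\tau*\tau$ because $\tau q_t=0$.

Now we prove that $P^m\subset J_t$ for all even $m\ge2^{t+1}$. We use induction on $t$ and then downward induction on $m$, which is possible because $P$ is finite-dimensional. Let $u\in P^m$, and let $\tau$ annihilate $J_t$.

If $t=0$, then $u^2\in J_0$ by induction, and $q_0L_1\tilde u=L_0\tilde u$. So (4.6) gives $\langle u,\tau\rangle=0$.

If $t\ge1$, write $u=q_{t-1}p+b^2$ with $b\in J_{t-1}$. Then $b^2\in J_t$, since $(q_{t-1}a)^2=q_tL_1a$ for all $a\in A$. The weight of $p^2$ is $2(m-2^t+1)>m$, so $p^2\in J_t$. By (4.1) and (4.6), $\langle q_{t-1}p,\tau\rangle=0$. Hence $u\in J_t$.

Finally, if $m<2^{t+2}$, the element $b$ in (4.5) has weight less than $2^{t+1}$, and so is zero. ∎

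The following algebraic lemma will be used twice. In it, $Q_t$ is the ordinary Milnor primitive.

**Lemma 4.7.** *Let $U$ be an unstable module such that $U^k\subset Q_tU$ whenever $k$ is even and $2^{t+1}\le k<2^{t+2}$. Then $U^k=Sq^{k/2}U^{k/2}$ for all even $k>0$. The least even $k>0$ with $U^k\ne0$, if there is one, has the form $2^{t+2}-2$.*

*Proof.* Milnor's relation $Sq^iQ_j+Q_jSq^i=Q_{j+1}Sq^{i-2^{j+1}}$ gives
$$Sq^{2^{t+1}-1}=Q_0Sq^{2^{t+1}-2}\equiv Q_1Sq^{2^{t+1}-4}\equiv\cdots\equiv Q_t$$
modulo the right ideal generated by the $Sq^{2i}$ with $i>0$. So an element $Q_tp\in U^k$ equals $Sq^{2^{t+1}-1}p+\sum Sq^{2i}u_i$, where the $u_i$ have positive even degrees less than $k$. The degree of $p$ is at most $2^{t+1}-1$. Thus the first term vanishes unless $k=2^{t+2}-2$, when it is the top operation on $p$. The image of the top operation is a submodule, so both assertions follow by induction. ∎

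By 4.4 and 4.7,
$$\text{every element of $P$ of even weight is the square of an element of $P$.}\tag{4.8}$$
In particular, $P^{\rm even}$ is a submodule killed by all $q_j$. Dually, if $a\in A_*$ has odd weight, then $aq_j$ is decomposable. If $a$ is also primitive, then $aq_j$ is a decomposable primitive, and hence a square.

**Proposition 4.9.** *Let $u\in P^m$, with $m\equiv1\bmod4$ and $m>1$.*

*(a) If $u$ is a suspension, then $u\in r_0P$.*

*(b) If $u\in r_0P$ and $m>2^{t+2}$, then $u\in r_tP$.*

*Proof.* We regard (a) as the case $t=0$, and use induction on $t$ and then downward induction on $m$. Write $r=r_t$ and $q=q_t$.

If $t=0$, put $p=u$. If $t\ge1$, choose $p\in P$ with $u=r_{t-1}p$, so that $|p|\equiv3$ mod 4. Let $y=\tilde p$, which has even weight $n=|p|+1$. In either case, $R^{n-2}p$ has weight greater than $m$ and congruent to 1 mod 4. If $t=0$, it is a suspension. If $t\ge1$, it equals $r_0R^{n-4}p$, by the Adem relation for $R^2R^{n-4}$ and (4.8). By induction, it lies in $rP$. Thus
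$$L_2y=ry'+d,\qquad y'\in I,\quad d\in D.$$
Applying $r$ and (4.2), we get, for a lift $\tilde u$ of $u$,
$$L_0\tilde u=L_2qy+rd+r^2y'.\tag{4.10}$$

Suppose that $u\notin rP$. In odd weights, primitives and indecomposables agree. So there is a primitive $\tau\in A_*$ with $\langle u,\tau\rangle=1$ and $\tau r=0$. We evaluate the three terms on the right of (4.10) on $\tau*\tau$.

By (4.8), $qy=L_1\tilde b+d_1$ with $d_1\in D$. Hence $L_2qy=L_2d_1$ by (4.1). On $D$, the operation $L_2$ is dual to $V$. Since $V\tau=0$, the first term contributes zero.

For the second term, write $\tau q=z^2$, and put
$$\alpha=[z|z]*[z^2]+[z|z|z|z]\in\mathcal K_5.$$
Then $\partial\alpha=z^2*z^2=(\tau*\tau)r$. The class $\lambda y$ has internal weight $n-2$. So 4.3(c) gives
$$\langle rd,\tau*\tau\rangle=\langle\lambda d,\alpha\rangle=\langle\lambda y,V\alpha\rangle+\langle\lambda y',\alpha r\rangle.$$

We claim that $\langle\lambda y,V\alpha\rangle=0$. If $t\ge1$, then $z$ has odd weight, and $V\alpha=0$. If $t=0$, put $v=Vz$. As $z^2$ is primitive, $v^2=V(z^2)=0$. Thus $V\alpha=[v|v|v|v]$ is a cycle in the bar complex. Since $u$ is a suspension, the restriction of a representative of $y$ to $\Sigma B_3$ differs from a class on $\Sigma X$ by a class coming from $\Sigma(B_3/B_2)$. Hence $\lambda y$ restricts to a coboundary on the bar complex, and the claim follows.

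The third term is zero if $t\ge1$; in that case put $\beta=0$. If $t=0$, it is $q_1q_0y'$. Write $\tau q_1=s^2$, where $s$ has odd weight, and put
$$\beta=[s|s]*[\tau]+[\tau]*[s|s].$$
Then $\partial\beta=(\tau*\tau)q_1$. By (4.8), $q_0y'=L_1\tilde b'+d_2$ with $d_2\in D$. The class $q_1L_1\tilde b'=L_0q_0\tilde b'$ contributes $\langle b',\tau q_0\rangle$, which is zero since $\tau q_0$ is decomposable. Also $\lambda L_1\tilde b'=0$ by instability. So the third term contributes
$$\langle\lambda d_2,\beta\rangle=\langle\lambda y',\beta q_0\rangle.$$

Altogether, (4.10) yields
$$1=\langle\lambda y',\omega\rangle,\qquad\omega=\alpha r+\beta q_0.\tag{4.11}$$
The formula for $r^2$ shows that $\omega$ is a cycle. Its internal weight is $2m-2(2^{t+2}-2)\equiv2$ mod 4. We will show that it is a boundary, so that (4.11) contradicts 4.3(c).

Let $\mathcal T_i=\operatorname{Tor}_i^{A_*}(\mathbb F_2,\mathbb F_2)$. There is an exact sequence
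$$\bigoplus_{\substack{i+j=4\\ i,j\ge1}}\mathcal T_i\otimes\mathcal T_j\xrightarrow{\operatorname{sh}}\mathcal T_4\to H_5(\mathcal K)\to(\mathcal T_2\otimes\mathcal T_1)\oplus(\mathcal T_1\otimes\mathcal T_2).$$
By Borel's theorem for $A_*$, the algebra $\mathcal T$ is the tensor product of an exterior algebra on $\mathcal T_1$ and a divided power algebra on classes in $\mathcal T_2$ of even internal weight. Its indecomposables in $\mathcal T_4$ therefore have internal weight divisible by 4. So it suffices to show that $\omega$ maps to zero on the right.

The component in $\mathcal T_2\otimes\mathcal T_1$ is found by reducing the last entry of each symbol $[a|b]*[c]$ modulo decomposables. This kills the contribution of $\alpha r$. From $\beta q_0$ there remains
$$\bigl([sq_0|s]+[s|sq_0]\bigr)\otimes[\tau]=\operatorname{sh}([sq_0],[s])\otimes[\tau].$$
This is zero in $\mathcal T_2\otimes\mathcal T_1$, since $sq_0$ is decomposable. The other component vanishes in the same way. ∎

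*Proof of Theorem 2.1.* Let $U^k=G^{e(k+1)}$ when $e(k+1)\le4N-6$, and let $U^k=0$ otherwise. Let $Sq^j$ act on $U$ through $Sq^{ej}$.

If $e=2$, then $U$ is a truncation of $P$. If $e=4$, it is a truncation of $P/P^{\rm even}$, with $U^k=P^{2k+1}$. In both cases $U$ is an unstable module, and $Q_t$ acts as $q_t$ or $r_t$, respectively. By Propositions 4.4 and 4.9, $U$ satisfies the hypothesis of Lemma 4.7. With $n=e(k+1)$ and $2^i=e\,2^{t+1}$, that hypothesis gives (b), and the conclusions of the lemma give (a) and (c). ∎

## References

1. J. F. Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960), 20–104.
2. J. F. Adams, *On Chern characters and the structure of the unitary group*, Proc. Cambridge Philos. Soc. 57 (1961), 189–199.
3. J. F. Adams and M. F. Atiyah, *K-theory and the Hopf invariant*, Quart. J. Math. Oxford 17 (1966), 31–38.
4. T. Bauer, *Computation of the homotopy of the spectrum tmf*, Geom. Topol. Monogr. 13 (2008), 11–40.
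5. W. Browder, *Torsion in H-spaces*, Ann. of Math. 74 (1961), 24–51.
6. W. Browder and E. Thomas, *On the projective plane of an H-space*, Illinois J. Math. 7 (1963), 492–502.
7. A. Clark, *On $\pi_3$ of finite dimensional H-spaces*, Ann. of Math. 78 (1963), 193–196.
8. A. Clark, *Homotopy commutativity and the Moore spectral sequence*, Pacific J. Math. 15 (1965), 65–74.
9. M. Hill and T. Lawson, *Topological modular forms with level structure*, Invent. Math. 203 (2016), 359–416.
10. A. Jeanneret and J. P. Lin, *Connexité des H-espaces finis*, C. R. Acad. Sci. Paris Sér. I 315 (1992).
11. A. Jeanneret and U. Suter, *Réalisation topologique de certaines algèbres associées aux algèbres de Dickson*, in Lecture Notes in Math. 1509, Springer, 1992.
12. R. M. Kane, *On loop spaces without p torsion*, Pacific J. Math. 60 (1975), 189–201.
13. R. M. Kane, *Implications in Morava K-theory*, Mem. Amer. Math. Soc. 59 (1986), no. 340.
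14. G. Laures, *The topological q-expansion principle*, Topology 38 (1999), 387–425.
15. J. P. Lin, *Torsion in H-spaces, II*, Ann. of Math. 107 (1978), 41–88.
16. J. P. Lin, *Two torsion and the loop space conjecture*, Ann. of Math. 115 (1982), 35–91.
17. J. P. Lin, *On the Hopf algebra structure of the mod 2 cohomology of a finite H-space*, Publ. RIMS 20 (1984), 877–892.
18. J. P. Lin, *Steenrod connections and connectivity in H-spaces*, Mem. Amer. Math. Soc. 68 (1987), no. 369.
19. J. P. Lin, *The first homotopy group of a finite H-space*, J. Pure Appl. Algebra 90 (1993), 1–22.
20. J. Milnor, *The Steenrod algebra and its dual*, Ann. of Math. 67 (1958), 150–171.
21. J. Milnor and J. C. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965), 211–264.
22. E. Thomas, *Steenrod squares and H-spaces, I, II*, Ann. of Math. 77 (1963), 306–317; 81 (1965), 473–495.
23. A. Zabrodsky, *Cohomology operations and homotopy commutative H-spaces*, in Lecture Notes in Math. 168, Springer, 1970.
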